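\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
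\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frL}{\mathfrak{L}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\co}{\colon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Modularity of higher theta series via Artin--Schreier covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Modularity Conjecture for higher theta series on moduli stacks of Hermitian shtukas, a theorem of Feng--Yun--Zhang. The theta series of two Lagrangians are shown to be pullbacks of two explicit cycles on one Artin--Schreier cover. These cycles are compared by classical intersection theory. The argument uses no motivic sheaves or categorical traces, and treats all coranks and similitude factors at once.
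\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}
Fix an \'etale double cover $\nu\co X'\to X$ of a smooth, projective, geometrically connected curve over a finite field $k=\mathbf F_q$ of odd characteristic. Let $\cG$ be a skew-Hermitian bundle of rank $2m$ on $X'$, and let $\cE\subset\cG$ be a Lagrangian subbundle. To this pair Feng, Yun and Zhang \cite{FYZ25} attach a \emph{higher theta series} $\wt Z^{n,r}_m(\cG,\cE)$. It is a weighted sum of special cycle classes of codimension $rm$ on the stack of Hermitian shtukas of rank $n$ with $r$ legs; see \S\ref{ssec:formulation}. Their Modularity Conjecture \cite[Conjecture 4.15]{FYZ25} is the following statement, which they proved in \cite[Theorem 1.1.1]{FYZ26}.

\begin{thm}\label{thm:main}
Let $1\le m\le n$ and $r\ge0$. Let $\cG$ be a skew-Hermitian bundle of rank $2m$ on $X'$, with any similitude factor. For all Lagrangian subbundles $\cE_1,\cE_2\subset\cG$,
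\[
\wt Z^{n,r}_m(\cG,\cE_1)=\wt Z^{n,r}_m(\cG,\cE_2)\in\CH_{r(n-m)}(\Sht^r_{GU(n)}).
\]
\end{thm}

The purpose of this paper is to give a simpler proof. The legs are unrestricted, and the cover may be split. From the theory of shtukas we quote two facts, both stated in \S\ref{ssec:formulation}: the smoothness of the moduli stack, and the description of the special cycle classes in \cite{FYZ25}.

\subsection{Prior work}
Theorem \ref{thm:main} is a function field counterpart of Kudla's conjectures on arithmetic theta series \cite{Kud04}. For results over number fields, see \cite{KM90,Bor99,Zha09,BWR15,HM25}. Over function fields the theorem was reached in three stages.
\begin{enumerate}
\item \emph{Cohomology of the generic fiber.} Feng--Yun--Zhang \cite{FYZ23} proved this case, introducing a derived Fourier transform and a sheaf-cycle correspondence.
\item \emph{Chow group of the generic fiber.} Feng--Khan \cite{FK24} lifted both tools to motivic sheaves.
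\item \emph{Chow group of the whole stack.} The proof in \cite{FYZ26} bounds the dimensions of special cycles for $m\le n/3$, and deduces that their classes are categorical traces in that range (the Trace Conjecture). It compares these traces using the motivic derived Fourier transform \cite{Zho26} and a trace formula for non-proper maps. An embedding trick then removes the bound on $m$. The details are written out for the trivial similitude factor.
\end{enumerate}
None of these tools is needed here. We do not reprove the other results of \cite{FYZ26}, namely the Trace Conjecture in low corank and supermodularity.

\subsection{On the proof}
\subsubsection{A double sum}
Let $V$ be a finite-dimensional $k$-vector space with a symmetric bilinear form, let $f\co U\to V$ be a linear map from another finite-dimensional space, and let $g\co V\to U^*$ be its adjoint. Sum $\psi(\ip{v,v}+2\ip{fu,v})$ over $U\times V$ in the two possible orders, where $\psi$ is a nontrivial character of $k$. The result is
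\begin{equation}\label{eq:toy}
|U|\sum_{gv=0}\psi(\ip{v,v})=\Big(\sum_{v\in V}\psi(\ip{v,v})\Big)\sum_{u\in U}\psi(-\ip{fu,fu}).
\end{equation}
For suitable $U$ and $V$ this is Theorem \ref{thm:main} with $r=0$. When $r>0$, each finite vector space becomes the kernel of an operator $\partial$ of the form ``linear minus Frobenius-linear'' between vector bundles on the stack of shtukas. The kernel that replaces $V$ is finite \'etale as long as the legs avoid a certain divisor. Along that divisor it need not be proper, so one cannot sum over it.

\subsubsection{Relaxing the Frobenius equation}
We replace the equations $\partial v=0$ and $\partial u=0$ by $\partial v=fx$ and $\partial u=x$, where $x$ is a new variable. This leads to two \emph{smooth} group schemes $\Lambda$ and $\Lambda'$ of the same dimension. Both are finite over a single Artin--Schreier cover $\wt P$. The two theta series are obtained by pulling back their classes along the sections of $\wt P$ above the origin.

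Over the generic point of the stack of shtukas, an explicit rational equivalence shows that the $\psi$-components of $[\Lambda]$ and $[\Lambda']$ are proportional (Proposition \ref{prop:generic}). The main observation is that, on \emph{every} fiber of $\wt P$, the $\psi$-component of the Chow group vanishes above the relative dimension of $\Lambda$ (Proposition \ref{prop:vanishing}). So there is no room for an error term over the bad locus. This holds in every corank, whatever the dimensions of the special cycles may be.

\subsubsection{Sources of the ideas}
Transverse Lagrangians, the quadratic space attached to them, and its Gauss sum come from the treatment of $r=0$ in \cite[\S2]{FYZ23}. We reprove the parts that we use. The principle of checking an identity where the legs are generic, and extending it for reasons of dimension or degree, is applied to different objects in \cite[\S\S4.3, 8.4]{FYZ26}. The $\psi$-component of a Chow group is an elementary stand-in for the Artin--Schreier motive of \cite{CHS26,FYZ26,Zho26}. Lemma \ref{lem:spread} is the spreading-out argument familiar from \cite{BS83}. Section \ref{sec:poisson} was guided by Serre duality for unipotent groups, as in \cite{BD06}; for related Gauss sums on such groups see \cite{Dat10,Tak23}.

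\section{Notation}

\subsection{Curves and characters}
We write $\sigma$ for the involution of $X'$ over $X$, and $\eta\co\Pic(X)\to\{\pm1\}$ for the associated character, which is trivial on norms. Degrees are taken over $k$, and are summed over the components of $X'$. The linear dual of $\cE$ is $\cE^*$. The letter $\psi$ denotes a nontrivial character $k\to\ol{\mathbf Q}^\times$, and
\[
\wp(t):=t-t^q.
\]
We use Lang's theorem in this form: a $q$-semilinear bijection $\Fr$ of a finite-dimensional vector space over an algebraically closed extension of $k$ fixes a basis. In particular $1-\Fr$ is a finite \'etale surjection.

\subsection{Chow groups}\label{ssec:chow}
Chow groups have coefficients in $\ol{\mathbf Q}$. For Deligne--Mumford stacks of finite type over a field we use proper pushforward, flat pullback, refined Gysin maps, homotopy invariance and the right exact localization sequence \cite{Ful98,Vis89}. The Chow group of the stack of shtukas is the inverse limit of those of its quasi-compact open substacks, as in \cite[\S9.1.1]{FYZ26}. Fiber products are classical unless they are called derived. Derived ones are used only to match our classes with those of \cite{FYZ25}.

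\section{Isotypic Chow groups}

\subsection{Two vanishing criteria}
Suppose that the additive group $k$ acts on a Deligne--Mumford stack $Y$ of finite type over a field. Let $\CH_j(Y)_\psi$ be the quotient of $\CH_j(Y)$ by the relations $c_*\xi=\psi(c)\xi$ for $c\in k$. Passing to this quotient is an exact functor, so the localization sequence is preserved. A $k$-invariant class has image zero in it.

\begin{lemma}\label{lem:connected}
Let $Y$ be a scheme of finite type over an algebraically closed field. If the action of $k$ extends to a smooth connected unipotent group $G\supset k$, then $\CH_*(Y)_\psi=0$.
\end{lemma}

\begin{proof}
As a variety, $G$ is an affine space. By homotopy invariance all of its points act trivially on $\CH_*(Y)$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $T$ be a separated Deligne--Mumford stack of finite type over a field. Let $Y\to T$ be an affine morphism of finite type, with an action of $k$ over $T$.
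\begin{enumerate}
\item Suppose $T$ is integral. If $\xi\in\CH_j(Y)_\psi$ vanishes on the geometric generic fiber, then $\xi$ comes from $\CH_j(Y|_{T'})_\psi$ for some closed substack $T'\subsetneq T$.
\item Suppose that $\CH_{j-\dim T'}(Y_{\bar t})_\psi=0$ for every integral closed substack $T'\subset T$, where $\bar t$ is the geometric generic point of $T'$. Then $\CH_j(Y)_\psi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an \'etale map $T_0\to T$ from an integral affine scheme. A rational equivalence on the geometric generic fiber is defined over a finite extension of the function field of $T_0$. Hence $\xi$ vanishes on $Y\times_TT_1$, for some integral scheme $T_1$ that is finite and flat over a dense open of $T_0$. The map $T_1\to T$ is finite and flat over a dense open $T^\circ\subset T$. Pulling back and pushing forward multiplies $\xi|_{T^\circ}$ by the degree, so $\xi|_{T^\circ}=0$. Now use the localization sequence.

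(2) This follows from (1) by Noetherian induction on $T$.
\end{proof}

\subsection{The basic rational equivalence}

\begin{lemma}\label{lem:swap}
Let $C$ be a vector space of dimension $d$ over a field containing $k$, and let
\[
H=\{(a,b,t)\in C\times C^*\times\mathbf A^1:\ \wp(t)=2\ip{a,b}\}.
\]
Then $[a=0,\,t=0]=(-1)^d\,[b=0,\,t=0]$ in $\CH_d(H)$.
\end{lemma}

\begin{proof}
Choose dual coordinates. For $0\le i\le d$, let $L_i\subset H$ be the linear space where $t$, $b_1,\dots,b_i$ and $a_{i+1},\dots,a_d$ vanish. For $i\ge1$, the subvariety of $H$ where $b_1,\dots,b_{i-1}$ and $a_{i+1},\dots,a_d$ vanish is the hypersurface $\wp(t)=2a_ib_i$ in the remaining coordinates. The divisor of $t$ on it is $L_{i-1}+L_i$. Hence $[L_0]=(-1)^d[L_d]$.
\end{proof}

\section{A Poisson formula for cycles}\label{sec:poisson}

This section proves a version of \eqref{eq:toy} in Chow groups. The curve plays no role in it. Let $S$ be a smooth, connected, separated Deligne--Mumford stack of finite type over $k$. We identify vector bundles on $S$ with their total spaces, and take products over $S$.

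\subsection{Chains}
Fix an integer $\ell\ge1$. The index $j$ runs through $\{0,\frac12,1,\dots,\ell\}$, while $i$ is always an integer.

A \emph{chain} $E$ consists of vector bundles $E_j$ on $S$, linear \emph{transition maps}, and an isomorphism, arranged as follows:
\[
E_0\leftarrow E_{1/2}\to E_1\leftarrow\cdots\leftarrow E_{\ell-1/2}\to E_\ell\cong\Frob_S^*E_0.
\]
Let $\Fr\co E_0\to E_\ell$ be the relative $q$-Frobenius, and put
\[
E^\flat=\prod_{i=1}^\ell E_{i-1/2},\qquad E^\natural=\prod_{i=1}^\ell E_i.
\]
Write $e^-\in E_{i-1}$ and $e^+\in E_i$ for the images of $e\in E_{i-1/2}$. Define homomorphisms of group schemes $E^\flat\to E^\natural$ by
\begin{equation}\label{eq:alphaphi}
\alpha(e)=(e_{1/2}^+,\dots,e_{\ell-1/2}^+),\qquad
\phi(e)=(e_{3/2}^-,\dots,e_{\ell-1/2}^-,\Fr e_{1/2}^-),\qquad
\partial=\alpha-\phi.
\end{equation}
They commute with morphisms of chains. Since $\Fr$ has zero differential, the differential of $\partial$ relative to $S$ is block triangular, and its diagonal blocks are the maps $E_{i-1/2}\to E_i$.

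A \emph{pairing} of chains $E,E'$ is a family of bilinear maps $\ip{\,,}\co E_j\times E'_j\to\mathbf A^1$, compatible with the transition maps and with the isomorphisms at $j=\ell$. In particular $\ip{\Fr e,\Fr e'}=\ip{e,e'}^q$. On $E^\natural\times E'^\natural$ we write $\ip{\,,}$ for the sum of the $\ell$ pairings. On $E^\flat\times E'^\flat$ we put $\beta(e,e')=\ip{e_{1/2},e'_{1/2}}$. Then
\begin{equation}\label{eq:telescope}
\ip{\alpha e,\alpha e'}-\ip{\phi e,\phi e'}=\wp(\beta(e,e')),
\end{equation}
because the terms of index $\frac32,\dots,\ell-\frac12$ cancel.

\subsection{Setup and statement}

\begin{defn}\label{def:datum}
A \emph{Poisson datum} on $S$ consists of morphisms of chains $U\xrightarrow{f}V\xrightarrow{g}W$, a symmetric pairing of $V$ with itself, and a pairing of $U$ with $W$. We require $\ip{u,gv}=\ip{fu,v}$, and the following conditions.
\begin{enumerate}
\item[(P1)] The bundles $U_0,U_1,\dots,U_\ell$ have the same rank $N$. The transition maps of $U$ are injective on geometric fibers.
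\item[(P2)] The pairing identifies $W_i$ with $U_i^*$. The transition maps identify $W_{i-1/2}$ with the bundle of pairs in $U_{i-1}^*\oplus U_i^*$ whose two members have the same restriction to $U_{i-1/2}$.
\item[(P3)] On geometric fibers, each transition map of $V$ is injective on the kernel of $g$, and $V_{i-1/2}\oplus U_i\to V_i$ is surjective.
\item[(P4)] At the generic point of $S$, the transition maps of $V$ are isomorphisms.
\end{enumerate}
\end{defn}

Fix a Poisson datum, and put $d=\ell N-\rank U^\flat$. Let $M$ be the kernel of $\partial\co V^\flat\to V^\natural$ at the geometric generic point of $S$. By (P4) and Lang's theorem, $\partial$ is finite \'etale there, and $M$ is a $k$-structure on the fiber of $V_0$. By \eqref{eq:telescope}, $\beta$ takes values in $k$ on $M$. Define the Gauss sum
\[
\gamma=\sum_{v\in M}\psi(\beta(v,v)).
\]

We introduce four group schemes over $S$:
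\begin{align*}
K&=\{\mu\in W^\flat:\partial\mu=0\},&
P&=\{(x,\lambda)\in U^\natural\times W^\flat:\partial\lambda=gfx\},\\
\Lambda&=\{(x,v)\in U^\natural\times V^\flat:\partial v=fx\},&
\Lambda'&=U^\flat\times K.
\end{align*}
Consider the function $\Phi(x,\lambda)=\ip{x,\alpha\lambda+\phi\lambda}$ on $P$, and its Artin--Schreier cover
\[
\wt P=\{(x,\lambda,w)\in P\times\mathbf A^1:\ \wp(w)=\Phi(x,\lambda)\}.
\]
The group $k$ acts on $\wt P$ by translating $w$. For $(x,v)\in\Lambda$, $(x,\lambda)\in P$, $u\in U^\flat$ and $\mu\in K$, equation \eqref{eq:telescope} and the equality $\alpha\mu=\phi\mu$ give
\begin{align}
\Phi(x,gv)&=\ip{\alpha v-\phi v,\alpha v+\phi v}=\wp(\beta(v,v)),\label{eq:Phi1}\\
\Phi(x,\lambda+\mu)&=\Phi(x,\lambda)+2\ip{x,\alpha\mu},\label{eq:Phi2}\\
\ip{\partial u,\alpha\mu}&=\wp(\beta(u,\mu)).\notag
\end{align}
We therefore have morphisms
\begin{align*}
\iota\co\Lambda&\to\wt P,&(x,v)&\mapsto\big(x,\ gv,\ \beta(v,v)\big),\\
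\iota'\co\Lambda'&\to\wt P,&(u,\mu)&\mapsto\big(\partial u,\ gfu+\mu,\ \beta(fu,fu)+2\beta(u,\mu)\big).
\end{align*}

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item $K$ is smooth over $S$ of relative dimension $d$, and $P\to U^\natural$ is a $K$-torsor.
\item $\Lambda$ and $\Lambda'$ are smooth over $S$ of relative dimension $\ell N$.
\item $\iota$ and $\iota'$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (P1) and (P2), the map $W_{i-1/2}\to W_i$ is surjective, with kernel $(U_{i-1}/U_{i-1/2})^*$. So $\partial\co W^\flat\to W^\natural$ is smooth of relative dimension $d$. On each geometric fiber its image is an open subgroup of a connected group, so it is surjective.

(2) By (P3), the map $U^\natural\times V^\flat\to V^\natural$ given by $(x,v)\mapsto\partial v-fx$ is smooth. By (P4), $V^\flat$ and $V^\natural$ have the same rank. This proves the claim for $\Lambda$. The claim for $\Lambda'$ follows from (1).

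(3) It is enough to show that $\Lambda$ and $\Lambda'$ are finite over $P$. These two maps are base changes of the affine morphisms
\[
(\partial,g)\co V^\flat\to V^\natural\times W^\flat\qquad\text{and}\qquad\partial\co U^\flat\to U^\natural.
\]
We check the valuative criterion for the first. Take a discrete valuation ring over $S$, and a point $v$ of $V^\flat$ over its fraction field such that $\partial v$ and $gv$ are integral. Let $\rho_i\ge0$ be the pole order of $v_{i-1/2}$. By (P3), $V_{i-1/2}$ is a subbundle of both $V_{i-1}\oplus W_{i-1/2}$ and $V_i\oplus W_{i-1/2}$. As $gv$ is integral, both $v_{i-1/2}^\pm$ have pole order $\rho_i$. As $\partial v$ is integral, $\rho_1=\dots=\rho_\ell=q\rho_1$. So all $\rho_i$ vanish. The second morphism is handled in the same way, using (P1).
\end{proof}

\begin{thm}\label{thm:poisson}
In $\CH_{\dim S+\ell N}(\wt P)_\psi$ we have
\[
(-1)^dq^N\,\iota_*[\Lambda]=\gamma\,\iota'_*[\Lambda'].
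\]
\end{thm}

Before giving the proof, we derive the analogue of \eqref{eq:toy}. Let $z\co S\to P$ be the zero section, which is a regular embedding. Its preimages in $\Lambda$ and $\Lambda'$ are
\[
Z=\{v\in V^\flat:\partial v=0,\ gv=0\},\qquad Z'=\{u\in U^\flat:\partial u=0\},
\]
where $\mu=-gfu$ on $Z'$. They are finite over $S$, and carry the refined classes $z^![\Lambda]$ and $z^![\Lambda']$ of dimension $\dim S-d$. The coordinate $w$ restricts to locally constant $k$-valued functions:
\begin{equation}\label{eq:w}
w=\beta(v,v)\ \text{ on }Z,\qquad w=-\beta(fu,fu)\ \text{ on }Z'.
\end{equation}
Let $\Theta_\psi,\Theta'_\psi\in\CH_{\dim S-d}(S)$ be the pushforwards of $\psi(w)\,z^![\Lambda]$ and $\psi(w)\,z^![\Lambda']$.

\begin{cor}\label{cor:poisson}
We have $(-1)^dq^N\,\Theta_\psi=\gamma\,\Theta'_\psi$.
\end{cor}

\begin{proof}
For $c\in k$, let $z_c\co S\to\wt P$ be the section $(0,0,c)$. The map $\sum_c\psi(c)z_c^*$ factors through $\CH_*(\wt P)_\psi$. Gysin maps commute with proper pushforward, and $\wt P\to P$ is \'etale. So this map sends $\iota_*[\Lambda]$ to $\Theta_\psi$, and $\iota'_*[\Lambda']$ to $\Theta'_\psi$.
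\end{proof}

\subsection{Summation by parts}\label{ssec:parts}
In \S\S\ref{ssec:parts}--\ref{ssec:vanishing} we fix a point of $S$ with values in an algebraically closed field $\Omega$. Every symbol denotes the fiber at that point.

By (P1), we can choose isomorphisms $U_{i-1}\cong U_i$ that match the two embeddings of $U_{i-1/2}$. All the $U_i$ are then identified with one vector space $\sU$, and the $U_{i-1/2}$ are subspaces of it. The maps $\Fr$ become semilinear bijections of $\sU$ and $\sU^*$. Their fixed vectors form dual $k$-vector spaces $\sU(k)$ and $\sU^*(k)$ of dimension $N$.

Put $A=\sU^\ell\supset U^\flat$ and $C=A/U^\flat$, so that $\dim C=d$. Write $\bar u\in C$ for the class of $u=(u_{1/2},\dots,u_{\ell-1/2})\in A$. Formula \eqref{eq:alphaphi} extends $\partial$ to
\[
\partial\co A\to U^\natural,\qquad \partial u=(u_{1/2}-u_{3/2},\ \dots,\ u_{\ell-1/2}-\Fr u_{1/2}).
\]
Solving $\partial u=x$ amounts to solving $u_{1/2}-\Fr u_{1/2}=\sum_ix_i$. So this map is a torsor under $\sU(k)$, embedded diagonally in $A$.

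By (P2), $K$ is the group of sequences $(\mu_0,\dots,\mu_\ell)$ in $\sU^*$ such that $\mu_\ell=\Fr\mu_0$ and each $\mu_i-\mu_{i-1}$ vanishes on $U_{i-1/2}$. In these terms $\alpha\mu=(\mu_1,\dots,\mu_\ell)$. Define
\[
\delta\co K\to C^*,\qquad\delta\mu=(\mu_i-\mu_{i-1})_{1\le i\le\ell}.
\]
Solving $\delta\mu=b$ amounts to solving $\Fr\mu_0-\mu_0=\sum_ib_i$. So $\delta$ is a torsor under $\sU^*(k)$. Rearranging the sum gives
\begin{equation}\label{eq:parts}
\ip{\partial u,\alpha\mu}=\wp(\ip{u_{1/2},\mu_0})+\ip{\bar u,\delta\mu}\qquad(u\in A,\ \mu\in K).
\end{equation}

\subsection{The generic fiber}

\begin{prop}\label{prop:generic}
The identity of Theorem \ref{thm:poisson} holds on the geometric generic fiber.
\end{prop}

\begin{proof}
Here $\Lambda\to U^\natural$ is finite \'etale, since $\partial\co V^\flat\to V^\natural$ is. Hence
\[
B=\Lambda\times_{U^\natural}A=\{(v,u)\in V^\flat\times A:\partial v=f\partial u\}
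\]
is finite \'etale over $A$. It is also a $\sU(k)$-torsor over $\Lambda$. Put
\[
Y=\{(v,u,\mu,t)\in B\times K\times\mathbf A^1:\ \wp(t)=2\ip{\bar u,\delta\mu}\}.
\]
By \eqref{eq:Phi1}, \eqref{eq:Phi2} and \eqref{eq:parts}, there is a morphism
\[
h\co Y\to\wt P,\qquad h(v,u,\mu,t)=\big(\partial u,\ gv+\mu,\ \beta(v,v)+2\ip{u_{1/2},\mu_0}+t\big).
\]
It is finite, because $Y\to B\times K$ is finite and $B\times K\to P$ is a base change of the finite map $B\to U^\natural$.

The map $(\bar u,\delta\mu,t)$ from $Y$ to the hypersurface $H$ of Lemma \ref{lem:swap} is smooth, being a base change of $B\times K\to C\times C^*$. Pull back the relation of that lemma to $Y$, and push it forward by $h$. We get
\begin{equation}\label{eq:two-sides}
h_*[\bar u=0,\,t=0]=(-1)^d\,h_*[\delta\mu=0,\,t=0].
\end{equation}

On the left, $u\in U^\flat$ and $v=fu+v'$ with $v'\in M$. Substitute $\mu'=\mu+gv'\in K$. Then $h$ becomes
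\[
(v',u,\mu')\mapsto\big(\partial u,\ gfu+\mu',\ \beta(fu,fu)+2\beta(u,\mu')+\beta(v',v')\big).
\]
For fixed $v'$, this is $\iota'$ followed by translation by $\beta(v',v')\in k$. So the left side of \eqref{eq:two-sides} has image $\gamma\,\iota'_*[\Lambda']$ in $\CH_{\ell N}(\wt P)_\psi$.

On the right, there is one copy of $B$ for each $\mu_0\in\sU^*(k)$. Translating $u$ by $u'\in\sU(k)$ is an automorphism of this copy, and $h$ intertwines it with translation by $2\ip{u',\mu_0}\in k$. If $\mu_0\ne0$, the pushforward of the copy is therefore $k$-invariant, and contributes zero. The copy with $\mu_0=0$ contributes $q^N\iota_*[\Lambda]$.
\end{proof}

\subsection{Vanishing on every fiber}\label{ssec:vanishing}

\begin{prop}\label{prop:vanishing}
On every geometric fiber, $\CH_e(\wt P)_\psi=0$ for all $e>\ell N$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:spread}(2) to $\wt P\to U^\natural$, whose fibers have dimension $d$. Let $T\subset U^\natural$ be an integral closed subscheme, with geometric generic point $x\in U^\natural(\Omega')$. If $\dim T\le\ell N-d$, then $e-\dim T>d$ and there is nothing to check. Assume that $\dim T>\ell N-d=\dim U^\flat$. We will show that $\CH_*(\wt P_x)_\psi=0$.

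Choose $u\in A(\Omega')$ with $\partial u=x$. The transcendence degree of $u$ over $\Omega$ exceeds $\dim U^\flat$, so $\bar u\notin C(\Omega)$. Consider the smooth unipotent group
\[
G=\{(\mu,t)\in K_{\Omega'}\times\mathbf G_a:\ \wp(t)=2\ip{\bar u,\delta\mu}\}.
\]
By \eqref{eq:Phi2} and \eqref{eq:parts}, it acts on $\wt P_x$ by
\[
(\lambda,w)\mapsto(\lambda+\mu,\ w+2\ip{u_{1/2},\mu_0}+t).
\]
Its subgroup $k=\{\mu=0\}$ acts in the given way. By Lemma \ref{lem:connected}, it suffices to prove that $k$ lies in the identity component $G^\circ$.

Scaling by $k^\times$ preserves $G$, so $k\cap G^\circ$ is either $0$ or $k$. Suppose it is $0$. Then $G^\circ\to K^\circ_{\Omega'}$ is an isomorphism. For $a\in C(\Omega')$, let $H_a$ be the $k$-torsor over $C^*_{\Omega'}$ with equation $\wp(t)=2\ip{a,b}$. We have just seen that $\bar u$ belongs to
\[
\Sigma=\{a\in C(\Omega'):\ H_a\text{ becomes trivial on }K^\circ_{\Omega'}\}.
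\]
The map $\delta\co K^\circ\to C^*$ is a connected finite Galois cover, so it trivializes only finitely many $k$-torsors up to isomorphism. The $H_a$ are pairwise non-isomorphic, since a nonzero linear form is not $\wp$ of a polynomial. Thus $\Sigma$ is finite. It is stable under $\Aut(\Omega'/\Omega)$, so it lies in $C(\Omega)$. This contradicts $\bar u\notin C(\Omega)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:poisson}}
By Proposition \ref{prop:generic} and Lemma \ref{lem:spread}(1), the difference of the two sides comes from $\CH_{\dim S+\ell N}(\wt P|_{S'})_\psi$ for some closed substack $S'\subsetneq S$. Every integral closed $T\subset S'$ satisfies $\dim S+\ell N-\dim T>\ell N$. So that group is zero, by Proposition \ref{prop:vanishing} and Lemma \ref{lem:spread}(2). \qed

\section{Proof of the Modularity Conjecture}

\subsection{Formulation}\label{ssec:formulation}
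Fix a line bundle $\frL$ on $X$. A \emph{Hermitian bundle} is a vector bundle of rank $n$ on $X'$ with a perfect Hermitian form $h_{\cF}$ valued in $\nu^*(\omega_X\otimes\frL)$. Forms are linear in the first variable. A $T$-point of the stack $\Sht=\Sht^r_{U(n),\frL}$ consists of legs $x'_1,\dots,x'_r\in X'(T)$ and a diagram of vector bundles on $X'\times T$,
\[
\cF_0\supset\cF_{1/2}\subset\cF_1\supset\cdots\supset\cF_{r-1/2}\subset\cF_r\cong(\mathrm{id}\times\Frob_T)^*\cF_0.
\]
Here the $\cF_i$ are Hermitian, the last isomorphism is an isometry, and the forms of $\cF_{i-1}$ and $\cF_i$ agree on $\cF_{i-1/2}$. The quotients $\cF_{i-1}/\cF_{i-1/2}$ and $\cF_i/\cF_{i-1/2}$ are line bundles on the graphs of $x'_i$ and $\sigma x'_i$, respectively. We put $\ell=r$ if $r>0$. If $r=0$, we put $\ell=1$ and $\cF_{1/2}=\cF_1=\cF_0$.

Let $\cE$ be a vector bundle of rank $m$ on $X'$. The special cycle $\cZ_\cE^r$ classifies shtukas with maps $t_j\co\cE\to\cF_j$ compatible with the whole diagram. Pulling back $h_\cF$ gives a Hermitian map $a(t)\co\cE\to\sigma^*\cE^*\otimes\nu^*(\omega_X\otimes\frL)$ defined over $k$. This divides $\cZ^r_\cE$ into finitely many open and closed pieces $\cZ^r_\cE(a)$, which are finite over $\Sht$. Each has a virtual class $[\cZ^r_\cE(a)]$ of dimension $r(n-m)$ \cite[\S4]{FYZ25}. We use the same symbol for its pushforward to $\Sht$.

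These are the two facts that we quote.
\begin{enumerate}
\item[(F1)] \cite[Lemma 6.9]{FYZ24}, \cite[\S2.3]{FYZ25}. The stack $\Sht$ is separated, Deligne--Mumford and locally of finite type. The map $\Sht\to(X')^r$ is smooth of relative dimension $r(n-1)$.
\item[(F2)] \cite[Proposition 5.35 and Theorem 6.6]{FYZ25}. Let $\mathbf E_j$ be the derived total space of the perfect complex $\RHom(\cE,\cF_j)$ on $\Sht$. Let $\mathscr Z_\cE$ be the derived equalizer of the maps $\alpha,\phi\co\mathbf E^\flat\to\mathbf E^\natural$ given by \eqref{eq:alphaphi}. Then $\mathscr Z_\cE$ is quasi-smooth with classical truncation $\cZ^r_\cE$, and its fundamental class restricts to $[\cZ^r_\cE(a)]$ on each piece.
\end{enumerate}
In \cite{FYZ25}, $\mathscr Z_\cE$ is presented as the Frobenius fixed locus of a correspondence of derived vector bundles, lying over the Hecke correspondence of Hermitian bundles. Taking fixed points on the base first gives the presentation in (F2). We also recall that the derived pullback of a smooth stack $\Lambda$ along a regular embedding $z$ of smooth stacks has fundamental class $z^![\Lambda]$ \cite[\S3]{Kha19}.

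Now let $\cG$ be a vector bundle of rank $2m$ on $X'$, with a perfect skew-Hermitian form $h_\cG$ valued in $\nu^*\frL$. A \emph{Lagrangian} is an isotropic subbundle $\cE$ of rank $m$. It satisfies $\cG/\cE\cong\sigma^*\cE^*\otimes\nu^*\frL$. The extension class $e_{\cG,\cE}\in\Ext^1(\cG/\cE,\cE)$ therefore pairs with Hermitian maps $a$ by Serre duality. Fix a character $\chi\co\Pic(X')\to\ol{\mathbf Q}^\times$ with $\chi\circ\nu^*=\eta^n$. The higher theta series is
\begin{equation}\label{eq:theta}
\begin{gathered}
\wt Z^{n,r}_m(\cG,\cE)=\chi(\det\cE)\,q^{n(\deg\cE-\deg\frL-\deg\omega_X)/2}\,\vartheta(\cE),\\
\text{where}\quad\vartheta(\cE)=\sum_a\psi(\ip{e_{\cG,\cE},a})\,[\cZ^r_\cE(a)].
\end{gathered}
\end{equation}
In Theorem \ref{thm:main} this class is pushed forward from $\Sht$ to $\Sht^r_{GU(n)}$. We prove the identity already on $\Sht$.

\subsection{Reductions}\label{ssec:reductions}
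By \S\ref{ssec:chow}, it suffices to work on a nonempty, connected, quasi-compact open substack $S\subset\Sht$. Two Lagrangians are \emph{transverse} if their intersection is zero. Call a Lagrangian $\cE'$ \emph{negative} if $H^1(\cE'^*\otimes\cF_j)=0$ for all $j$, at every geometric point of $S$.

\begin{lemma}\label{lem:negative}
Given Lagrangians $\cE_1$ and $\cE_2$, there is a negative Lagrangian transverse to both.
\end{lemma}

\begin{proof}
Since $S$ is quasi-compact, there is a line bundle $\cN$ on $X'$ such that all $\cF_j\otimes\omega_{X'}^{-1}\otimes\cN$ are globally generated at all geometric points of $S$. If $H^0(\cE'\otimes\cN)=0$, then $\Hom(\cF_j,\cE'\otimes\omega_{X'})=0$ at these points, so $\cE'$ is negative by Serre duality.

Lagrangians correspond to $k(X)$-points of the Lagrangian Grassmannian of the generic fiber of $\cG$. This variety is a form of $\mathrm{Gr}(m,2m)$. Its rational points are dense, because the Lagrangians transverse to $\cE_1$ form an open affine space. Being transverse to $\cE_2$ is a nonempty open condition. So is the condition of not containing a given nonzero vector. We impose the latter for each nonzero element of the finite set $H^0(\cG\otimes\cN)$.
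\end{proof}

It thus remains to prove
\begin{equation}\label{eq:goal}
\wt Z^{n,r}_m(\cG,\cE)|_S=\wt Z^{n,r}_m(\cG,\cE')|_S
\end{equation}
when $\cE$ is arbitrary and $\cE'$ is negative and transverse to $\cE$. Fix such a pair.

\subsection{The Poisson datum of two Lagrangians}\label{ssec:datum}
On $X\times S$, consider the vector bundles
\[
\cM_j=\nu_*\cHom(\cG,\cF_j),\qquad\cI_j=\nu_*\cHom(\cG/\cE,\cF_j),\qquad\cI'_j=\nu_*\cHom(\cG/\cE',\cF_j).
\]
Then $\cM_j/\cI_j=\nu_*\cHom(\cE,\cF_j)$, and likewise for $\cE'$. A local section $t$ of $\cM_j$ has an adjoint $t^\dagger\co\cF_j\to\cG\otimes\omega_{X'}$, defined by $h_\cG(t^\dagger y,y')=h_\cF(y,ty')$. Put
\[
\{t,t'\}=\Tr_{X'/X}\tr(t^\dagger t')\in\omega_X.
\]
This form is alternating, since $h_\cF$ is Hermitian and $h_\cG$ is skew-Hermitian. The subbundles $\cI_j$ and $\cI'_j$ are isotropic. For integral $j$, the form is perfect and they are Lagrangian. For a function $b$ on $X'$ we have $\{bt,t'\}=\{t,\sigma(b)t'\}$.

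By transversality, the map $(\cG/\cE)^*\oplus(\cG/\cE')^*\to\cG^*$ is injective, with torsion cokernel $Q$. Put
\[
\cQ_j=\cM_j/(\cI_j\oplus\cI'_j)=\nu_*(Q\otimes\cF_j).
\]
There is an exact sequence
\begin{equation}\label{eq:ses}
0\to\cI'_j\to\cM_j/\cI_j\to\cQ_j\to0.
\end{equation}
Let $\pi\co X\times S\to S$ be the projection, and define
\[
U_j=\pi_*(\cM_j/\cI'_j),\qquad V_j=\pi_*\cQ_j,\qquad W_j=R^1\pi_*\cI'_j.
\]
On geometric fibers, negativity says that $H^1(\cM_j/\cI'_j)=0$. By Serre duality $H^0(\cI'_i)=0$, and so $H^0(\cI'_{i-1/2})=0$ too. Hence $U_j$, $V_j$ and $W_j$ are vector bundles whose formation commutes with base change, and they form three chains. Let $f\co U\to V$ be induced by the quotient map, and let $g\co V\to W$ be the connecting map of \eqref{eq:ses}. Then
\begin{equation}\label{eq:complexes}
\RHom(\cE,\cF_j)\simeq[V_j\xrightarrow{g}W_j],\qquad\RHom(\cE',\cF_j)\simeq U_j,
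\end{equation}
compatibly with the transition maps and Frobenius.

We next define the pairings. Choose an effective divisor $D$ on $X$ whose ideal kills $Q$. The projections $\pr$ and $\pr'$ of $\cM_j$ onto $\cI_j$ and $\cI'_j$ are defined away from $D$, and have poles bounded by $D$. By isotropy,
\[
\{t,\pr't'\}=\{\pr t,t'\}.
\]
This is regular if $t$ or $t'$ lies in $\cI_j\oplus\cI'_j$. Summing residues along $D$ therefore gives a bilinear form on $V_j$,
\[
\ip{v,v'}=\Res\{v,\pr'v'\}.
\]
It has three properties.
\begin{itemize}
\item It is symmetric, because $\{t,\pr't'\}-\{t',\pr't\}=\{t,t'\}$ is regular.
\item It changes sign when $\cE$ and $\cE'$ are exchanged, because $\pr+\pr'=1$.
\item It is nondegenerate on fibers for integral $j$. Indeed, if $\{t,\pr't'\}$ has zero residue for all regular $t$, then $\pr't'$ is regular, so $t'\in\cI_j\oplus\cI'_j$.
\end{itemize}
We pair $U_j$ with $W_j$ by means of $\{\,,\}$ and the trace $R^1\pi_*\omega_X\cong\cO_S$, normalized to send the class of a principal part to the sum of its residues. For $u\in U_j$, the map $\{u,\pr'(-)\}$ sends \eqref{eq:ses} to the sequence $0\to\omega_X\to\omega_X(D)\to\omega_X(D)/\omega_X\to0$. Comparing connecting maps gives
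\begin{equation}\label{eq:adjoint}
\ip{u,gv}=\ip{fu,v}.
\end{equation}
Both pairings are built from the forms $h_\cF$ and from data defined over $k$, so they are pairings of chains.

\begin{lemma}\label{lem:datum}
This is a Poisson datum, with $d=rm$ and $N=n(m\deg\frL-\deg\cE')$.
\end{lemma}

\begin{proof}
(P1) The transition maps of $U$ come from injections of sheaves. The Hermitian form gives $\deg\cF_i=n(\deg\omega_X+\deg\frL)$, and the Euler characteristic of $\cO_{X'}$ is $-\deg\omega_X$. Riemann--Roch now gives the value of $N$. For $r>0$, it also shows that each $U_{i-1/2}$ has rank $N-m$. So $d=rm$, and this is clear for $r=0$.

(P2) The first assertion is Serre duality. For the second, let $\cF^\sharp$ be the Hermitian dual of $\cF_{i-1/2}$. It contains $\cF_{i-1}$ and $\cF_i$. The sequence
\[
0\to\cF_{i-1/2}\to\cF_{i-1}\oplus\cF_i\xrightarrow{(1,-1)}\cF^\sharp\to0
\]
is exact. Indeed, the graphs of $x'_i$ and $\sigma x'_i$ are disjoint, so locally one summand in the middle equals $\cF_{i-1/2}$ and the other equals $\cF^\sharp$. Apply $\nu_*\cHom(\cG/\cE',-)$. The last term becomes the Serre dual of $\cM_{i-1/2}/\cI'_{i-1/2}$, so the cohomology sequence is
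\[
0\to W_{i-1/2}\to U_{i-1}^*\oplus U_i^*\to U_{i-1/2}^*\to0.
\]

(P3) On a geometric fiber, the kernel of $g$ on $V_j$ is $\Hom(\cE,\cF_j)$. The transition maps are injective on it. The cokernel of $V_{i-1/2}\to V_i$ is $H^0(Q\otimes(\cF_i/\cF_{i-1/2}))$. Since $\cE'^*$ surjects onto $Q$, this is a quotient of $H^0(\cE'^*\otimes(\cF_i/\cF_{i-1/2}))$. The latter is $U_i/U_{i-1/2}$ by negativity.

(P4) By (F1), the legs of the generic point of $S$ avoid $\nu^{-1}(D)$.
\end{proof}

\subsection{The special cycles}

\begin{lemma}\label{lem:cycles}
We have $Z=\cZ^r_\cE|_S$ and $Z'=\cZ^r_{\cE'}|_S$. The classes $z^![\Lambda]$ and $z^![\Lambda']$ are their virtual classes.
\end{lemma}

\begin{proof}
In this proof all fiber products are derived. For a chain $E$, let $\mathscr K(E)$ be the derived equalizer of $\alpha$ and $\phi$, that is, the derived zero locus of $\partial$. By the proof of Lemma \ref{lem:geometry}, $P$ and $\Lambda$ are zero loci of smooth maps, so they agree with the corresponding derived zero loci. Hence
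\[
\Lambda\times_{U^\natural}S=\mathscr K(V),\qquad P\times_{U^\natural}S=\mathscr K(W),\qquad\Lambda'=U^\flat\times_{U^\natural}P.
\]
By \eqref{eq:complexes}, $\mathbf E_j|_S=V_j\times_{W_j}S$. Equalizers commute with fiber products, so
\[
\mathscr Z_\cE|_S=\mathscr K(V)\times_{\mathscr K(W)}S=\Lambda\times_PS,\qquad
\mathscr Z_{\cE'}|_S=\mathscr K(U)=\Lambda'\times_PS.
\]
Now apply (F2).
\end{proof}

\begin{lemma}\label{lem:phase}
There is a constant $\kappa\in k^\times$ such that $w=-\kappa\ip{e_{\cG,\cE},a}$ on $\cZ^r_\cE(a)|_S$, and $w=-\kappa\ip{e_{\cG,\cE'},a}$ on $\cZ^r_{\cE'}(a)|_S$.
\end{lemma}

\begin{proof}
We work at a geometric point. View a map $t\co\cE'\to\cF_0$ as a section of $\cM_0/\cI'_0$, and let $\bar t=ft$ be its image in $V_0$. Consider the extension
\[
0\to\cI'_0\to\cM_0\to\cM_0/\cI'_0\to0.
\]
Up to a universal sign, its connecting map sends $t$ to $t\circ e_{\cG,\cE'}\in\Ext^1(\cG/\cE',\cF_0)$. Pairing the result with $t$ gives the trace of $t^\dagger t\circ e_{\cG,\cE'}=a(t)\circ e_{\cG,\cE'}$, with that sign. This is $\kappa\ip{e_{\cG,\cE'},a(t)}$, where $\kappa\in k^\times$ depends only on the conventions for signs and traces in Serre duality.

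The extension above maps to \eqref{eq:ses}, so its connecting map is $gf$. By \eqref{eq:adjoint},
\[
\kappa\ip{e_{\cG,\cE'},a(t)}=\ip{t,gft}=\ip{\bar t,\bar t}.
\]
This computation on a fiber does not use negativity, so we may exchange the two Lagrangians. Doing so negates the form on $V_0$. For $t\co\cE\to\cF_0$ with image $\bar t\in V_0$, we get $\kappa\ip{e_{\cG,\cE},a(t)}=-\ip{\bar t,\bar t}$. The lemma follows from \eqref{eq:w}.
\end{proof}

Apply Corollary \ref{cor:poisson} to the character $c\mapsto\psi(-c/\kappa)$, and let $\gamma$ be the Gauss sum for that character. The last three lemmas give
\begin{equation}\label{eq:comparison}
(-1)^{rm}q^N\,\vartheta(\cE)|_S=\gamma\,\vartheta(\cE')|_S.
\end{equation}

\subsection{The constants}
It remains to evaluate $\gamma$ and $(-1)^{rm}$. Both computations are of a known kind; compare \cite[Lemma 2.3.8]{FYZ23} and \cite[\S6]{FYZ24}. We give proofs that cover every $\frL$. Write $\dv Q$ for the divisor of lengths of $Q$, $\det Q=\cO_{X'}(\dv Q)$, and $\deg Q$ for its degree.

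\begin{lemma}\label{lem:gauss}
For every nontrivial character $\psi$, we have $\gamma=\chi(\det Q)\,q^{n\deg Q/2}$.
\end{lemma}

\begin{proof}
The finite group $M$ is a module over the ring of functions on $\nu^{-1}(D)$, and is a $k$-structure on $H^0(Q\otimes\cF_0)$. So it is a torsion sheaf on $X'$ with $\dv M=n\dv Q$ and $|M|=q^{n\deg Q}$. The form $\beta$ on $M$ is symmetric and nondegenerate, and $\beta(bv,v')=\beta(v,\sigma(b)v')$ for functions $b$. We claim that every torsion sheaf $M$ with such a form satisfies
\[
\dv M=\nu^*D_M\qquad\text{and}\qquad\sum_{v\in M}\psi(\beta(v,v))=\eta(D_M)\,|M|^{1/2}
\]
for some divisor $D_M$ on $X$. Granting this, $\dv Q$ is $\sigma$-invariant, hence of the form $\nu^*D_Q$. Then $\eta(D_M)=\eta(D_Q)^n=\chi(\det Q)$, as required.

We prove the claim by induction on the length. Let $I\subset M$ be a simple submodule, supported at a closed point $y$. Since $I^\perp$ is a submodule, either $I\subset I^\perp$ or $M=I\oplus I^\perp$.

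In the first case, the sum for $M$ is $|I|$ times the sum for $I^\perp/I$. The two divisors differ by $y+\sigma y=\nu^*\nu_*y$, and $\eta(\nu_*y)=1$.

In the second case, the sum factors, so we may assume that $M=I$. Then $y=\sigma y$ lies over an inert point $y_0$, and we identify $I$ with $k(y)$. We have $\beta(b,b)=\beta(b\sigma(b),1)$, which is a nonzero $k$-linear function of the norm of $b$. Put $q_0=|k(y_0)|$. The norm $k(y)^\times\to k(y_0)^\times$ has fibers of size $q_0+1$. So the sum is $1-(q_0+1)=\eta(y_0)|I|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:parity}
If $\Sht$ is nonempty, then $(-1)^r=\eta(\frL)^n$.
\end{lemma}

\begin{proof}
We work with divisors on $X'_{\bar k}$, and let $\tau$ denote pullback by $\mathrm{id}\times\Frob_{\bar k}$. A divisor killed by $\nu_*$ has the form $\sigma R-R$. Put $\epsilon(\sigma R-R)=(-1)^{\deg R}$. This is well defined because $\sigma$ has no fixed points, and it is $\tau$-invariant. If $\nu_*R$ is defined over $k$, then
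\begin{equation}\label{eq:epsilon}
\epsilon(\tau R-R)=\eta(\nu_*R).
\end{equation}
Indeed, the left side depends only on $\nu_*R$, and is multiplicative in it. For a closed point of $X$ of degree $e$, take $R=y+\tau y+\dots+\tau^{e-1}y$ with $y$ above it. Then $\tau R-R=\tau^ey-y$. This is $0$ if the point splits, and $\sigma y-y$ otherwise.

Take a $\bar k$-point of $\Sht$. The line bundle $\det\cF_0$ has a Hermitian form valued in the pullback of $(\omega_X\otimes\frL)^{\otimes n}$. Fix a nonzero rational section $s_0$ of the latter bundle, defined over $k$. By Tsen's theorem, $\det\cF_0$ has a rational section $s$ of norm $s_0$. Put $R=\dv s$, so that $\nu_*R=\dv s_0$.

Both $s$ and $\tau s$ are rational sections of $\det\cF_r=(\det\cF_0)(\sum_i(\sigma x'_i-x'_i))$, and both have norm $s_0$. By Hilbert's Theorem 90, $\tau s/s=\sigma(b)/b$ for some rational function $b$. Taking divisors,
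\[
\tau R-R=(\sigma-1)\Big(\dv b+\sum_{i=1}^rx'_i\Big).
\]
By \eqref{eq:epsilon}, $(-1)^r=\eta(\omega_X\otimes\frL)^n$. Finally $\eta(\omega_X)=1$, because the canonical class of a curve over a finite field is a square \cite[Ch.~XIII, \S12, Theorem 13]{Wei74}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:main}}
The exact sequence $0\to(\cG/\cE')^*\to\cE^*\to Q\to0$ gives
\[
\det Q\cong(\det\cE)^{-1}\otimes\sigma^*(\det\cE')^{-1}\otimes\nu^*\frL^{\otimes m}.
\]
Since $\eta$ is trivial on norms, $\chi\circ\sigma^*=\chi^{-1}$. Lemmas \ref{lem:parity} and \ref{lem:datum} therefore give
\[
\chi(\det Q)=(-1)^{rm}\,\frac{\chi(\det\cE')}{\chi(\det\cE)},\qquad
\frac{n\deg Q}{2}-N=\frac{n(\deg\cE'-\deg\cE)}{2}.
\]
Insert these and Lemma \ref{lem:gauss} into \eqref{eq:comparison}. The signs $(-1)^{rm}$ cancel, leaving
\[
\chi(\det\cE)\,q^{n\deg\cE/2}\,\vartheta(\cE)|_S=\chi(\det\cE')\,q^{n\deg\cE'/2}\,\vartheta(\cE')|_S.
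\]
By \eqref{eq:theta}, this is \eqref{eq:goal}. Theorem \ref{thm:main} follows by \S\ref{ssec:reductions}. \qed

\begin{thebibliography}{BWR15}

\bibitem[BD06]{BD06} M.~Boyarchenko and V.~Drinfeld, \emph{A motivated introduction to character sheaves and the orbit method for unipotent groups in positive characteristic}, arXiv:math/0609769.

\bibitem[Bor99]{Bor99} R.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999), 219--233.

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[BWR15]{BWR15} J.~Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi \textbf{3} (2015), e7.

\bibitem[CHS26]{CHS26} R.~Cass, T.~van den Hove and J.~Scholbach, \emph{Exponential motives on the affine Grassmannian}, arXiv:2603.23435.

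\bibitem[Dat10]{Dat10} S.~Datta, \emph{Metric groups attached to biextensions}, Transform. Groups \textbf{15} (2010); arXiv:0809.5082.

\bibitem[FK24]{FK24} T.~Feng and A.~Khan, \emph{Modularity of higher theta series II: Chow group of the generic fiber}, arXiv:2403.19711.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[FYZ23]{FYZ23} T.~Feng, Z.~Yun and W.~Zhang, \emph{Modularity of higher theta series I: cohomology of the generic fiber}, arXiv:2308.10979.

\bibitem[FYZ24]{FYZ24} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. \textbf{235} (2024), 569--668.

\bibitem[FYZ25]{FYZ25} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher theta series for unitary groups over function fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{58} (2025), 275--388.

\bibitem[FYZ26]{FYZ26} T.~Feng, Z.~Yun and W.~Zhang, \emph{Modularity of higher theta series III: proof of the Modularity Conjecture}, arXiv:2608.07173.

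\bibitem[HM25]{HM25} B.~Howard and K.~Madapusi, \emph{Kudla's modularity conjecture on integral models of orthogonal Shimura varieties}, Compos. Math. \textbf{161} (2025), 3380--3454.

\bibitem[Kha19]{Kha19} A.~Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[KM90]{KM90} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.

\bibitem[Kud04]{Kud04} S.~Kudla, \emph{Special cycles and derivatives of Eisenstein series}, in: Heegner points and Rankin $L$-series, MSRI Publ. \textbf{49}, Cambridge Univ. Press, 2004, 243--270.

\bibitem[Tak23]{Tak23} D.~Takeuchi, \emph{Quadratic $\ell$-adic sheaf and its Heisenberg group}, arXiv:2305.15164.

\bibitem[Vis89]{Vis89} A.~Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. \textbf{97} (1989), 613--670.

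\bibitem[Wei74]{Wei74} A.~Weil, \emph{Basic number theory}, 3rd ed., Springer, 1974.

\bibitem[Zha09]{Zha09} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

\bibitem[Zho26]{Zho26} T.~Zhou, \emph{A motivic derived Fourier transform}, arXiv:2608.22501.

\end{thebibliography}

\end{document}
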